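\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ve}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Implosion from Small Smooth Data for the Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the state of rest of a three-dimensional gas is unstable in $L^\infty$ under smooth, compactly supported perturbations. For the Euler equations with adiabatic exponent $\gamma>5/3$, and for potential flow with $1<\gamma<3$, we construct spherically symmetric data which tend to zero in $C_c^\infty$ and whose entropy solutions reach a fixed positive amplitude. For the Euler equations with $\gamma$ sufficiently large these solutions implode: the pressure and the velocity become infinite at the origin in finite time. The leading profiles of the data are $C^1$-dense among radial profiles. The growth is carried by an exponentially weak shock, which is sent toward the origin when the outgoing wave breaks and which we follow from its birth to its collapse. In particular, the small-amplitude picture underlying Landau's law of decay does not cover all small smooth data.
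\end{abstract}

\tableofcontents

\section{Introduction}

We consider a polytropic gas in $\R^3$, governed by
\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho\bv)=0,\qquad
\pa_t(\rho\bv)+\dv(\rho\bv\otimes\bv)+\nabla p=0,\qquad
\pa_t\mathcal E+\dv((\mathcal E+p)\bv)=0,
\end{equation}
where $\mathcal E=\frac12\rho|\bv|^2+p/(\gamma-1)$, near the state of rest $(\rho,\bv,p)=(1,0,1/\gamma)$. We also consider potential flow, in which $\bv=\nabla\Phi$, $p=\rho^\gamma/\gamma$, the potential is continuous across shocks, and
\begin{equation}\label{pot}
\pa_t\rho+\dv(\rho\nabla\Phi)=0,\qquad
\pa_t\Phi+\tfrac12|\nabla\Phi|^2+\frac{\rho^{\gamma-1}-1}{\gamma-1}=0 .
\end{equation}
This is a quasilinear wave equation which violates the null condition.

A smooth, compactly supported, irrotational disturbance of size $\ve$ breaks at a time $T\approx e^{c/\ve}$. According to Landau \cite{La}, it then settles into an $N$-wave bounded by two shocks of strength $1/(t\sqrt{\log t})$. Ginsberg and Rodnianski \cite{GR} proved, for \eqref{pot} and without symmetry, that this two-shock state is globally stable and develops no further singularities. They asked whether solutions with small smooth data approach it, and pointed out that this is unknown even for radial data.

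Any attempt to reach that state by perturbation theory presupposes an answer to a more basic question: \emph{does a solution with small smooth data remain small after shocks have formed?} In one dimension it does, by Glimm's theorem \cite{Gl}. In three dimensions the amplitude has already decayed to $\ve/T$ when the first shock appears, which seems to make matters easier. We show that the answer is nevertheless no. Here is a rough version of our main result, Theorem \ref{main}.

\begin{theorem}\label{rough}
Let $\gamma>5/3$. There are $\eta>0$ and radial initial data for \eqref{euler}, equal to the state of rest outside a fixed ball and converging to it in $C^\infty$, with the following properties.
\begin{itemize}
\item Each of these data launches an entropy solution, locally Lipschitz away from two shocks and a contact discontinuity, whose velocity reaches $\eta/4$. The same holds for \eqref{pot} when $1<\gamma<3$.
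\item There is an absolute constant $\gamma_0$ such that, if $\gamma\ge\gamma_0$, the solution of \eqref{euler} exists on $[0,T_*)\times\R^3$ for some $T_*<\infty$, and
\[
\|p(t)\|_{L^\infty}\to\infty,\qquad\|\bv(t)\|_{L^\infty}\to\infty\qquad\text{as }t\to T_* .
\]
\end{itemize}
\end{theorem}

What blows up here is the solution itself, and not only its gradient. The solutions are of the classical kind, with finitely many fronts and with Lax's inequalities at each shock. The data have the form $\ve U_F+o(\ve)$, and the profiles $U_F$ that can occur are $C^1$-dense among radial profiles.

\subsection{Strategy of the proof}

\subsubsection*{The reflected shock}
We arrange that an interval of outgoing characteristics meets in a single sphere, of radius about $T$. This is the first singularity. It produces at once an outgoing shock of strength about $\delta=\ve/T$. A shock and a simple wave agree only to second order, so a wave of strength about $\delta^3$ must also travel inward. Under our assumptions on $\gamma$ it is a shock. The role of $\gamma=5/3$ in such interactions goes back to von Neumann \cite{vN,CF}.

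\subsubsection*{Amplification of a weak shock}
Linear acoustics predicts that the incoming shock has strength $A/r$, with $A\approx T\delta^3$. To confirm this down to $r=A/\eta$ we must cross about $1/\ve$ dyadic scales without accumulating errors. We use the characteristic derivatives of $r\log p$, whose equations contain no linear terms.

There is a second difficulty. Since the data are smooth, the characteristics next to the focusing interval almost focus, and the gradient near the focus is as large as $\delta/(y\log^2y)$ at distance $y$. We show that each steep characteristic is absorbed by one of the two shocks before it can form a new one.

\subsubsection*{Collapse of a strong shock}
Beyond this point the amplitude is not small. We use scale-invariant derivatives $X,Y$ of $\log p$. As $\gamma\to\infty$ they satisfy a closed system, which does not involve the state of the gas:
\[
\pa_-Y=\tfrac12Y^2-\tfrac32XY-X,\qquad \pa_+X=\tfrac12X^2-\tfrac32XY+Y .
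\]
We find barriers for this system which hold at every shock strength and have enough room to survive for large finite $\gamma$. They exclude secondary shocks up to the collapse and force the pressure to grow like a power of $1/r$. No self-similar solution is used.

\subsection{Background and related results}

Breakdown for small data is due to Sideris \cite{Si}, and its geometry was described by Christodoulou \cite{Ch07}. Klainerman, Wang, Yang and Yu \cite{KWYY} recently showed that a shock forms for all small, nontrivial, compactly supported irrotational data. Continuation for a short time with a shock was achieved in \cite{Yin,CL} in spherical symmetry and in \cite{Ch19} for potential flow. For small radial data with a $1/r$ tail, \cite{ASY} constructs maximal developments and global smooth solutions. The amplitude is small in all of these solutions. Global radial finite-energy solutions of the isentropic equations were built in \cite{CP,CW}; that theory allows unbounded solutions but does not decide whether they occur. Rauch \cite{Ra} showed that $BV$ estimates fail in several dimensions, by a linearization argument which uses data with unbounded higher derivatives.

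Unbounded solutions begin with Guderley's self-similar converging shock \cite{Gu}, treated rigorously in \cite{JT,JLS}. Smooth implosions were found by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}; see also \cite{BCG,CSV2}. The work closest to ours is that of Cialdea, Shkoller and Vicol \cite{CSV}, who construct shock-free classical data that evolve into Guderley's solution. All of these constructions are based on a self-similar profile and start from large data. The passage of a converging shock from weak to strong is described approximately by the Chester--Chisnell--Whitham rule \cite{Wh}, and it was computed in \cite{PHPM}. We know of no earlier proof of amplitude growth from small smooth data.

Our derivative equations are in the tradition of Lax \cite{Lax} and John \cite{Jo}. The limit $\gamma\to\infty$ leads to the pressure gradient system, whose characteristic decomposition is well known \cite{Zh}.

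\subsection{Further developments}

The theorem has the following limits. We have not computed $\gamma_0$, and for $5/3<\gamma<\gamma_0$ we prove instability but not blowup. For \eqref{euler} with $\gamma<5/3$, and for the isentropic system, the reflected wave is a rarefaction and our argument does not apply. The data are tuned so as to focus exactly. Since a merger of two weak shocks reflects a wave of the same type, we expect the same behavior on an open set of data, but we do not prove this. We make no claim of uniqueness among general weak solutions.

Finally, Landau's law concerns the wave zone as $t\to\infty$, and our result does not contradict it. It shows that, for the equations above, a proof of that law for all small smooth data has to pass through solutions which are not small.

\section{Notation and definitions}

All solutions are radial, with radial velocity $u$. We write
\[
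\theta=\tfrac{\gamma-1}2,\quad\kappa=\tfrac{1+\theta}2,\quad\kappa'=\tfrac{1-\theta}2,\qquad
q=\tfrac1\gamma\log(\gamma p),\quad\sigma=\tfrac12(q-\log\rho),\quad U=(q,u,\sigma).
\]
Thus $\sigma$ is a multiple of the entropy, and the sound speed is $c=e^{\theta q+\sigma}$. Put $D_0=\pa_t+u\pa_r$ and $D_\pm=D_0\pm c\pa_r$. Their integral curves are the particle paths and the outgoing and incoming characteristics. For smooth solutions, \eqref{euler} reads
\begin{equation}\label{char}
D_\pm q\pm c^{-1}D_\pm u=-2u/r,\qquad D_0\sigma=0,
\end{equation}
and \eqref{pot} is the case $\sigma=0$. The Riemann variables are $w=H+u$ and $z=H-u$, where $H=(c-e^\sigma)/\theta$. If $\sigma=0$, then
\begin{equation}\label{riem}
D_+w=D_-z=-2cu/r,\qquad u+c=1+\kappa w-\kappa'z,\qquad u-c=-1+\kappa'w-\kappa z.
\end{equation}

We treat two cases together:
\[
\text{(E) the system \eqref{euler} with }\gamma>5/3;\qquad\qquad\text{(P) the system \eqref{pot} with }1<\gamma<3.
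\]
An entropy solution is a weak solution whose shocks are compressive.

\subsection{The equations for the derivatives}
Set $a=D_+q$, $b=D_-q$, $\zeta=c\,\pa_r\sigma$, and $\A=|a|+|b|+|\zeta|+|U|/r$. In Appendix \ref{appA} we derive
\begin{equation}\label{ab}
\begin{aligned}
D_-a&=\kappa a^2+\kappa'ab+\Big(\frac cr+\frac\zeta2\Big)(a-b)+\frac ur(3a+b)+\frac{6u^2}{r^2},\\
D_+b&=\kappa b^2+\kappa'ab+\Big(\frac cr+\frac\zeta2\Big)(a-b)+\frac ur(a+3b)+\frac{6u^2}{r^2}.
\end{aligned}
\end{equation}
The linear terms cancel in the equations for
\[
\alpha=D_+(rq)=ra+(u+c)q,\qquad\beta=D_-(rq)=rb+(u-c)q .
\]
For small $U$ we have
\begin{equation}\label{albe}
|D_-\alpha|\lesssim\A(|\alpha|+|U|)+r|\zeta||b|,\qquad
|D_+\beta|\lesssim\A(|\beta|+|U|)+r|\zeta||a| .
\end{equation}

\subsection{The jump conditions}
At a shock, a subscript $0$ marks the state ahead, and $j=q-q_0>0$ is the strength. We always have $\sigma_0=0$. The next two lemmas are proved in Appendix \ref{appB}.

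\begin{lemma}\label{RH}
Let $r=R(t)$ be an incoming shock with $|U_0|+j$ small. Then $\dot R-(u-c)\approx j\approx(u_0-c_0)-\dot R$ and $|\sigma|\lesssim j^3$. Along the shock,
\begin{gather*}
\Big|\frac d{dt}\log(Rj)\Big|\lesssim\A+\A_0,\qquad
|\zeta|\approx\Big|\frac{d\sigma}{dt}\Big|\lesssim j^3\Big(\frac1r+\A+\A_0\Big),\\
|\beta-\beta_0|\lesssim j\big(r|b_0|+|U|+|U_0|\big)+j^3r\big(|a|+|a_0|\big).
\end{gather*}
The mirror statement, with $(a,\alpha)$ and $(b,\beta)$ interchanged, holds at an outgoing shock. At a contact discontinuity $q,u$ are continuous, and $|[\alpha]|+|[\beta]|\lesssim|[\sigma]|(r|a|+r|b|+|q|)$.
\end{lemma}

\begin{lemma}\label{RP}
Assume {\rm(E)} or {\rm(P)}. Let $U_L,U_R$ be small states with $\sigma=0$ and equal values of $z$, and let $d=q_L-q_R>0$. The solution of their Riemann problem consists of an incoming shock of strength $\approx d^3$, an outgoing shock of strength $\approx d$, and, in case {\rm(E)}, a contact discontinuity with $|[\sigma]|\lesssim d^3$.
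\end{lemma}

\subsection{The weight}
Let $\varphi(y)=1/(y\log^2y)$ for $0<y\le e^{-2}$, and continue it as a multiple of $y^{-3/2}$. It is decreasing and integrable, $\varphi(y/2)\lesssim\varphi(y)$, and $y\varphi(y)$ increases on $(0,e^{-2}]$. We write $\varphi_\delta(y)=\delta\varphi(\delta y)$, and we often use
\begin{equation}\label{dini}
y\varphi(y)\le\int_0^y\varphi=o(1)\qquad\text{for }y\lesssim\ve .
\end{equation}
Here and below $o(1)$ refers to $\ve\to0$. Outside Section \ref{strong}, implicit constants may depend on $\gamma$ and on the profile $F$ introduced next.

\section{The main theorem}

\subsection{Assumptions about the initial data}
For $F\in C_c^\infty(-1,1)$, the function $r^{-1}(F(r-t)-F(-r-t))$ solves the linear wave equation. The corresponding acoustic data are
\[
U_F=\Big(\frac{F'(r)-F'(-r)}r,\ \pa_r\frac{F(r)-F(-r)}r,\ 0\Big).
\]
Every smooth radial pair $(q,u)$ compactly supported in the open unit ball arises in this way.

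\begin{definition}
We call $F$ \emph{admissible} if $F''$ attains its minimum exactly on an interval $I=[\xi_1,\xi_2]$ with $\xi_1<\xi_2$, and $F''=\min F''+c_1\exp(-c_2/\operatorname{dist}(\cdot,I))$ near $I$, for some $c_1,c_2>0$. We then set $s_*=(2\kappa\max(-F''))^{-1}$.
\end{definition}

\begin{lemma}
The $U_F$ with $F$ admissible are $C^1$-dense among all the $U_F$.
\end{lemma}
\begin{proof}
We have $\|U_F\|_{C^1}\lesssim\|F\|_{C^3}$. Let $F\neq0$, and let $G=F''$ attain its minimum at $\xi_0$. Put $\varsigma=(\xi-\xi_0)/h$, and let $\chi$ be a cutoff equal to $1$ on $[-1,1]$. Let $\omega(\varsigma)=\exp(-1/(|\varsigma|-\frac12))$ for $|\varsigma|>\frac12$, and $\omega=0$ otherwise. The function
\[
(1-\chi(\varsigma))\,G+\chi(\varsigma)\big(G(\xi_0)-h^{3/2}+h^{3/2}\omega(\varsigma)\big)
\]
has a minimum of the required form and is within $O(h^{1/2})$ of $G$ in $C^1$. Its moments of orders $0$ and $1$ are $O(h^{5/2})$. We remove them by adding bumps of that size away from $\xi_0$, which does not affect the minimum. Integrating twice gives an admissible profile.
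\end{proof}

\subsection{The statement of the main theorem}

\begin{theorem}\label{main}
Assume {\rm(E)} or {\rm(P)}, and let $F$ be admissible. There are $\eta>0$, a ball, and, for all small $\ve$, smooth radial data $U^\ve$ supported in that ball, with $\sigma=0$ and $\ve^{-1}U^\ve\to U_F$ in $C^\infty$, for which the following hold.
\begin{enumerate}
\item[(a)] There are times $t_*<t_\sharp<3t_*$, with $\ve\log t_*\to s_*$, and a bounded entropy solution on $[0,t_\sharp]\times\R^3$ with data $U^\ve$. It is smooth for $t<t_*$. For $t>t_*$ it is locally Lipschitz away from an outgoing Lax shock, an incoming Lax shock $r=R(t)$, and, in case {\rm(E)}, a contact discontinuity. At time $t_\sharp$ the jumps of $q$ and $u$ across the incoming shock exceed $\eta/2$ in size.
\item[(b)] There is an absolute constant $\gamma_0$ such that, in case {\rm(E)} with $\gamma\ge\gamma_0$, the solution extends with the same structure to $[0,T_*)\times\R^3$, where $T_*<3t_*$. As $t\to T_*$ we have $R(t)\to0$, and behind the shock
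\[
p\ge c_\ve R(t)^{-1},\qquad|u|\ge c_\ve R(t)^{-1/2}\qquad\text{for some }c_\ve>0.
\]
\end{enumerate}
\end{theorem}

\subsection{Reduction to three propositions}
Throughout, $T=e^{s_*/\ve}$ and $\delta=\ve/T$. The first proposition supplies the data and the states into which the shocks will move.

\begin{prop}\label{classical}
There are data as in Theorem \ref{main} whose solution is smooth for $t<t_*$ and is singular at time $t_*$ only at one radius $r_*$, where $t_*,r_*=T+O(1)$. This solution has smooth isentropic extensions $U^-$ and $U^+$ on the inner and outer sides of $(t_*,r_*)$, with the following properties.

For small $h>0$ there are points $P_h^\pm\to(t_*,r_*)$, both of radius $r_1=r_*-h$. As $h\to0$, the states $U^\pm(P_h^\pm)$ converge to states with equal values of $z$ and with $q^--q^+\approx\delta$. Measure time from $P^-_h$ in {\rm(i)} and from $P_h^+$ in {\rm(ii)}, and let $t\le3T/2$.
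\begin{enumerate}
\item[(i)] If a curve $r=R(t)$ starts at $P^-_h$ and has $\dot R<\min(u^--c^-,-0.9)$, then $U^-$ is defined on and inside it. On the curve, $|U^-|+r|a^-|\lesssim\delta$ and $|b^-|\lesssim\delta\varphi(t)$.
\item[(ii)] If a curve $r=S(t)$ starts at $P^+_h$ and has $\dot S-(u^++c^+)\approx\delta$, then $U^+$ is defined on and outside it. On the curve, $|U^+|+r|a^+|\lesssim\delta$ and $|b^+|\lesssim\varphi_\delta(t)$.
\end{enumerate}
\end{prop}

Translate $U^-$ and $U^+$ in time so that both $P_h^\pm$ lie at $(0,r_1)$. This gives data which are smooth up to a single jump. We use two standard facts from Li and Yu \cite{LY}.
\begin{itemize}
\item If the Riemann problem at such a jump is solved by two Lax shocks and a contact, then there is a local piecewise smooth solution with the same structure.
\item This solution can be continued as long as the fronts stay away from $r=0$, the states stay in a compact set, the shock strengths stay bounded below, and the first derivatives stay bounded between the fronts.
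\end{itemize}
By Lemma \ref{RP} the first fact applies when $h$ is small. We call the result the \emph{$h$-solution}. It equals $U^\mp$ ahead of the shocks $r=R(t)$ and $r=S(t)$, and only the wedge between them is unknown.

Let $j(t)$ be the strength of the incoming shock, and put
\[
A=r_1j(0)\approx T\delta^3,\qquad m=m(r)=\delta+A/r,\qquad r_0=A/\eta .
\]
Let $t_0$ be the time at which $R=r_0$. By Lax's inequalities, the backward incoming characteristic through a point of the wedge meets the outgoing shock, at a time $y$. Likewise the backward outgoing characteristic meets the incoming shock, at a time $y'$. We divide the wedge along the characteristic $\mathcal C=\{y'=t_0\}$:
\[
\Omega_{\rm I}=\{y'\le t_0,\ t\le t_0+1.1r_0\},\qquad\Omega_{\rm II}=\{y'\ge t_0\}.
\]

\begin{prop}[The weak shock]\label{weak}
Let $\eta$ be small, and then let $\ve$ be small. For all small $h$, the following hold in $\Omega_{\rm I}$ for as long as the $h$-solution exists:
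\begin{equation}\label{weakbd}
|U|\lesssim m,\qquad|\alpha|\lesssim A\varphi_\delta(y)+m,\qquad|\beta|\lesssim T\delta\varphi(y')+m .
\end{equation}
Moreover $Rj=A(1+O(\eta))$, the outgoing shock has strength $\approx\delta$, and $\sigma$ has uniformly bounded variation. On $\mathcal C$ we have $r\le3r_0$ and
\begin{equation}\label{onC}
q=\frac Ar(1+O(\eta)),\qquad ra=-q(1+O(\eta)),\qquad rb=q(1+O(\eta)).
\end{equation}
\end{prop}

\begin{prop}[The strong shock]\label{strongprop}
Assume {\rm(E)} with $\gamma\ge\gamma_0$, and take $\eta$ and then $\ve$ small. For as long as the $h$-solution exists, $j$ increases for $t\ge t_0$, and $t\le t_0+1.1r_0$. In $\Omega_{\rm II}$, the quantities $q$, $u$, $\sigma$ and their first derivatives are bounded by a power of $1/r$, and on the shock $p\ge c_\ve R^{-1}$ and $|u|\ge c_\ve R^{-1/2}$. These bounds are uniform in $h$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
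By Proposition \ref{weak} and the continuation criterion, the $h$-solution exists until $t_0$. At that time $j=\eta(1+O(\eta))$. Under the hypotheses of (b), Proposition \ref{strongprop} continues it until a time $T^h\le t_0+1.1r_0$ at which $R=0$. Since $0.9\le|\dot R|\le C_\ve R^{-C}$, we have $c_\ve R^{C+1}\le T^h-t\le R/0.9$.

Now fix $\ve$ and let $h\to0$. By \eqref{labels} below, $y$ and $y'$ are bounded below once $t$ is. So for positive times before the collapse, $(q,u)$ is uniformly Lipschitz in the wedge. The entropy $\sigma$ has bounded variation, and by Lemma \ref{RH} it is uniformly Lipschitz away from the contact.

Along a subsequence, therefore, the fronts converge locally uniformly, the times $t_0$ and $T^h$ converge, and the solutions converge boundedly almost everywhere on compact sets before the collapse. The time translations tend to $t_*$ on both sides. The limit is thus a weak solution which continues that of Proposition \ref{classical}, and it inherits the shock inequalities and the stated bounds.
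\end{proof}

\section{The classical solution}

This section proves Proposition \ref{classical}. Put $B_*=2F'$ and $\Xi(\xi)=\xi+\kappa s_*B_*(\xi)$. Then $\Xi'\ge0$, with equality exactly on $I$, where $\Xi$ takes a constant value $x_*$. At a small distance $d$ from $I$ we have $\Xi'\approx e^{-c_2/d}$ and $|\Xi-x_*|\approx d^2e^{-c_2/d}$. Hence
\begin{equation}\label{edge}
1/\Xi'\approx\varphi(|\Xi-x_*|)\qquad\text{on }[-3,2]\setminus I.
\end{equation}

\subsection{A characteristic problem in the wave zone}
We prescribe the focusing and solve for the data. Let $\xi\in[-3,2]$ label the outgoing characteristics and $v\in[v_0,4T]$ the incoming ones. With $\lambda_\pm=u\pm c$, the equations \eqref{riem} become
\begin{equation}\label{hodo}
r_v=\lambda_+t_v,\qquad w_v=-\frac{2cu}r\,t_v,\qquad r_\xi=\lambda_-t_\xi,\qquad z_\xi=-\frac{2cu}r\,t_\xi .
\end{equation}
We use the unknowns $P=(B,\hat x)$ and $N=(Z,\varrho)$, where
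\[
B=rw/\ve,\quad Z=r^2z/\ve,\quad x=r-t,\quad\hat x=x-\ve\kappa B\log(v/T),\quad\varrho=r-v .
\]
The boundary conditions are $P=P_*:=(B_*,\Xi)$ on $v=T$, and $N=0$ on $\xi=2$.

Since $D_+(rw)=uw+cz$, the $v$-equations read
\begin{equation}\label{veq}
B_v=r^{-2}f_1\,r_v,\qquad x_v=(\ve\kappa B/r+\ve r^{-2}f_2)\,r_v,
\end{equation}
with $f_1,f_2$ smooth in $(B,Z,\ve,1/r)$. Note that $r_v/r-1/v=(v\varrho_v-\varrho)/(rv)$, and that $\ve\log(v/T)$ is bounded. Using also $t_\xi=x_\xi/(\lambda_--1)$, we can write \eqref{hodo} as
\begin{equation}\label{PN}
P_v=v^{-2}\mathcal F(P,N,vN_v;v),\qquad
N_\xi=\big(\tfrac12(B,1)+v^{-1}\mathcal G(P,N;v)\big)\big(\hat x_\xi+\ve\kappa\log(v/T)B_\xi\big).
\end{equation}
On bounded sets, and for $v_0$ large, all derivatives of $\mathcal F$ and $\mathcal G$ are bounded uniformly in $\ve$, where $v$-derivatives are taken with $v\pa_v$.

Integrate the first equation from $v=T$ and the second from $\xi=2$, and use the algebra norm $\|f\|=\sum_{i,k\le1}\sup|(v\pa_v)^i\pa_\xi^kf|$. The resulting map preserves a set $\{\|P-P_*\|\le1,\ \|N\|\le C\}$. Its $P$-component has Lipschitz constant $O(1/v_0)$. Its $N$-component has Lipschitz constant $O(1)$ in $P$ and $O(1/v_0)$ in $N$. So it is a contraction for $\|P\|+v_0^{-1/2}\|N\|$, once $v_0$ is fixed large, independently of $\ve$.

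Higher derivatives satisfy linear equations with the same contraction constant and with sources of lower order. By induction, all derivatives $(v\pa_v)^i\pa_\xi^k$ of $N$ and of $v(P-P_*)$ are bounded uniformly in $\ve$. For $\xi\ge1$ the solution is the state of rest, by uniqueness, and we extend it as such for larger $x$.

By \eqref{veq}, $x_v=\ve\kappa B_*/v+O(\ve v^{-2})$, and this may be differentiated in $\xi$. Thus
\begin{equation}\label{xformula}
x=\Xi+\ve\kappa B_*\log(v/T)+O(\ve|v^{-1}-T^{-1}|),
\end{equation}
again with $\xi$-derivatives. Put $\mu=x_\xi$ and $s=\ve\log v$. We have $\ve|v^{-1}-T^{-1}|\le(s_*-s)/v$ for $v\le T$, and therefore
\begin{equation}\label{mu}
\mu\ge\frac s{s_*}\Xi'+\frac12\Big(1-\frac s{s_*}\Big)\quad(v\le T),\qquad\quad
\mu=\Xi'+O(\delta|v-T|)\quad(v\ge T/2).
\end{equation}
Since $t_v\approx1$ and $\pa r/\pa\xi|_t\approx\mu$, we obtain a smooth solution in physical space wherever $\mu>0$. For $v\ge T/2$ it satisfies
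\begin{equation}\label{stripbd}
|U|\lesssim\delta,\qquad|a|=|q_v/t_v|\lesssim\delta/T,\qquad|b|=|q_\xi/t_\xi|\lesssim\delta/\mu .
\end{equation}

On $\{T\}\times I$ we have $\mu=0$, so $t$, $r$ and $z$ are constant there. This segment is the focus $(t_*,r_*)$. Across it $w=\ve B_*/r_*$ decreases by an amount $\approx\delta$.

It is the first singularity. Indeed, if $v>T$ and $t\le t_*$, then $\xi>\xi_2$ and $v-T\lesssim\Xi-x_*$. In that case $\mu\approx\Xi'>0$, by \eqref{edge} and \eqref{mu}.

\subsection{The data and the interior}
On bounded ranges of $v$, every limit of $U/\ve$ as $\ve\to0$ solves the linear acoustic equations and vanishes for $x\ge1$. Its potential therefore has the form $\tilde F(x)/r$. The bound $|B-B_*|\lesssim1/v$ forces $\tilde F=F$. So on these ranges $U/\ve$ converges in $C^\infty$ to the linear solution.

Let $\Phi$ be the potential in the strip, normalized to vanish for $\xi\ge1$. By \eqref{pot} and \eqref{xformula},
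\[
\Phi_\xi=\frac{\ve B_*}{2v}\,(1+\kappa sB_*')+O(\ve v^{-2}).
\]
The first term has integral zero over $[-1,1]$. Hence $\Phi=O(\ve r^{-2})$ for $\xi\le-1$, together with all its derivatives by $r\pa_r$ and $\pa_x$ in the coordinates $(r,x)$. In this part of the strip $x=\xi+O(\ve)$.

Write \eqref{pot} as a wave equation $\mathcal P(\Phi)=0$. Let $\Phi_1=\chi(x)\Phi$, where $\chi=1$ for $x\le-\frac32$ and $\chi=0$ for $x\ge-\frac54$. Let $f=\mathcal P(\Phi_1)$, extended by zero for $x\le-\frac32$. Then $f=O(\ve r^{-3})$, and so $\|\Gamma^kf(t)\|_{L^2}\lesssim\ve t^{-2}$ for all products of Klainerman's vector fields $\Gamma$. On bounded time intervals this norm is $o(\ve)$, because $F$ vanishes for $x\le-1$. Its time integral is therefore $o(\ve)$.

Fix a time $\bar t$, independent of $\ve$, at which the strip is complete. Solve $\mathcal P(\phi)=f$ for $t\ge\bar t$, with the data of $\Phi_1$, cut off in $-\frac52\le x\le-\frac94$. These data are also $o(\ve)$.

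We apply Klainerman's almost global existence theorem \cite{Kl}, \cite[Ch.~6]{Ho}, with the source included in the energy inequality. It states that compactly supported data and a source of total size $\ve'$, in these norms, give a smooth solution for $\log t\le c/\ve'$, with
\[
|\pa\Gamma^k\phi|\lesssim\ve'(1+t)^{-1}(1+|x|)^{-1/2},\qquad k\le2 .
\]
Since $\ve'=o(\ve)$, the solution $\phi$ exists for $t\le3T$. For $t\ge T/2$, the associated flow satisfies
\begin{equation}\label{intbd}
|U|\lesssim\delta,\qquad|a|\lesssim\delta/T,\qquad|b|\lesssim\delta(1+|x|)^{-3/2}.
\end{equation}

By the domain of dependence property, $\phi=\Phi_1$ for $x\ge-2$. So $\phi$ in $\{x\le-\frac32\}$ and the strip solution in $\{x\ge-2\}$ fit together. At time $\bar t$ the resulting flow is $\ve$ times the linear solution, up to $o(\ve)$ in $C^\infty$, and it has bounded support. Solving backward over the fixed interval $[0,\bar t]$ gives the data $U^\ve$.

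\subsection{The states ahead of the shocks}
Let $U^-$ be the part of the solution with $\xi<\xi_1$ and $v\le T$, together with the interior. Let $U^+$ be the part with $\xi>\xi_2$. Take $P_h^-$ to be the point of radius $r_*-h$ on $v=T$, and take $P_h^+=(t_*-2h,r_*-h)$.

On the curve in (i), $v$ decreases and $x_*-x\gtrsim h+t$. While the curve is in the strip, $|v-T|\lesssim x_*-x$. So \eqref{xformula} gives $x_*-\Xi\approx x_*-x$, and \eqref{mu} gives $\mu\gtrsim\Xi'$. Now (i) follows from \eqref{edge}, \eqref{stripbd} and \eqref{intbd}.

On the curve in (ii), put $d=\Xi(\xi)-x_*$. Then $d(0)\approx h$ and $|v-T|\lesssim h+t$. By \eqref{hodo}, $\mu\dot\xi\approx\dot S-\lambda_+\approx\delta$. As long as $d\approx h+\delta t$, we have $\delta|v-T|\lesssim d=o(1)\,\Xi'$, by \eqref{dini} and \eqref{edge}. So $\mu\approx\Xi'$ on and outside the curve, and $\dot d\approx\delta$. The comparison $d\approx h+\delta t$ therefore persists, and (ii) follows from \eqref{stripbd}.\qed

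\section{Estimates for the weak shock}

We prove Proposition \ref{weak} by continuity in time. Assume that in $\Omega_{\rm I}$, up to some time,
\begin{equation}\label{boot1}
|U|\le K_1m,\qquad|\alpha|\le K_2(A\varphi_\delta(y)+m),\qquad|\beta|\le K_3(T\delta\varphi(y')+m).
\end{equation}
Assume also that
\begin{equation}\label{boot2}
\int\A\,dt\le1\ \text{ on each incoming or outgoing characteristic},\qquad
\int(\A+\A_0)\,dt\le1\ \text{ on each shock}.
\end{equation}
These hold for small times, since $\varphi(0+)=\infty$. Implicit constants below do not depend on the $K_i$, and $C_K$ denotes a constant which does. In $\Omega_{\rm I}$ we have $r\ge r_0$, so $m\le2\eta$. We take $\eta$ small in terms of the $K_i$, and then $\ve$ so small that every $o(1)$ is at most $\eta^2$. Backward characteristics and particle paths do not leave $\Omega_{\rm I}$.

\subsection{The geometry of the characteristics}
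By Lemma \ref{RH} and \eqref{boot2}, $j\approx A/R$, and the outgoing shock has strength $\approx\delta$. In particular Proposition \ref{classical} applies to both shocks.

All acoustic speeds have size between $0.9$ and $1.1$. So the time remaining after the shock has passed a radius $R$ is at most $1.2R$. It follows that $R(y')\le r\le3R(y')$, that $t\le3T/2$, and that particles stay at comparable radii.

Let $J=\pa r/\pa y$ at fixed $t$. At the outgoing shock $J\approx2$. In the wedge $|D_-\log J|=|\pa_r(u-c)|\lesssim\A$, and at the contact $J$ changes by the ratio of the sound speeds. So $J\approx1$, and in the same way $|\pa r/\pa y'|\approx1$. Therefore:
\begin{itemize}
\item $dy/dt\approx1$ on outgoing characteristics, and $dy/dt\approx A/R$ on the incoming shock;
\item $dy'/dt\approx1$ on incoming characteristics, and $dy'/dt\approx\delta$ on the outgoing shock.
\end{itemize}
Both labels vanish at the vertex. Thus, with $\tau(y')=\log(r_1/R(y'))$, at every point
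\begin{equation}\label{labels}
y\gtrsim A\tau(y'),\qquad y'\gtrsim\delta y,\qquad t\lesssim y+y'.
\end{equation}
The first relation is a two-sided comparison on the incoming shock, and the second on the outgoing shock.

These relations say that steep characteristics are short-lived. On the incoming characteristic $y$ we have $\int dt/r\lesssim y/A$. The outgoing characteristic $y'$ lives for a time $\lesssim y'/\delta$. We also record that
\begin{equation}\label{late}
T\delta\varphi(y')\lesssim\delta\qquad\text{if }R(y')\le T/4 .
\end{equation}

\subsection{The entropy}
The entropy is constant on particle paths, and $D_\pm\sigma=\pm\zeta$. So $\int|\zeta|\,dt$ along a characteristic is the variation of $\sigma$ over the particles that it crosses. We compute this variation at the shocks, using Lemma \ref{RH} and \eqref{boot2}. It is $O(\delta^3)$ over the particles which crossed the outgoing shock, and $O(j(t)^3)$ over those which crossed the incoming shock before time $t$. The contact contributes $O(\delta^3)$. Hence, on any characteristic arc whose smallest radius is $r$,
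\begin{equation}\label{ent}
|\sigma|+\int|\zeta|\,dt\lesssim m(r)^3 ,
\end{equation}
and likewise on the shocks. From now on we count the jump of $\sigma$ at the contact as part of $\int|\zeta|\,dt$. By Lemma \ref{RH}, the integrated form of \eqref{albe} then holds across the contact.

\subsection{The time-integrated estimates}
By \eqref{boot1} and \eqref{ent}, we can improve \eqref{boot2} by integrating the three terms of $(m+A\varphi_\delta(y)+T\delta\varphi(y'))/r$.

The first contributes $\lesssim\delta\log(T/r_0)+A/r_0\lesssim\eta$ on every curve.

The second contributes $\lesssim y\varphi_\delta(y)$ on the incoming characteristic $y$. On the incoming shock and on outgoing curves it contributes $\lesssim\int\varphi_\delta\,dy$. Since $\delta y\lesssim\ve$, both are $o(1)$ by \eqref{dini}.

For the third we may assume $R(y')\ge T/4$, by \eqref{late}. It contributes $\lesssim\delta\int\varphi\lesssim\delta$ on incoming curves, and $\lesssim\int_0^{C\ve}\varphi$ on the outgoing shock. On the outgoing characteristic $y'$ it contributes $\lesssim\varphi(y')\min(y',\ve)$. All of these are $o(1)$.

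The same computations and Proposition \ref{classical} give $\int\A_0\,dt=o(1)$. So all the integrals in \eqref{boot2} are at most $C_K\eta$, and $Rj=A(1+O(C_K\eta))$.

\subsection{The pointwise estimates}
\emph{The bound for $\beta$.} An outgoing characteristic starts on the incoming shock, at a point with incoming label $y_s\approx A\tau(y')$. Along it $y\ge y_s$. By Lemma \ref{RH}, Proposition \ref{classical}, \eqref{albe} and \eqref{ent},
\[
|\beta|\lesssim T\delta\varphi(y')+\delta+C_K\eta m+C_Km^3A\varphi_\delta(y_s).
\]
To estimate the last term, note that $A\varphi_\delta(y_s)\approx\delta y_s\varphi(\delta y_s)/\tau$. If $R(y')\le T/4$, then $\tau\gtrsim1$ and this quantity is $o(1)$. Otherwise $m\approx\delta$, $\tau\approx y'/T$ and $\delta y_s\le\min(y',e^{-2})$, and the quantity is $\lesssim T\varphi(y')+T$. Since $T\delta^2=o(1)$, in both cases
\begin{equation}\label{betaimp}
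|\beta|\lesssim T\delta\varphi(y')+\delta+C_K\eta m .
\end{equation}

\emph{The bound for $\alpha$.} An incoming characteristic starts on the outgoing shock at time $y$, where $y'\approx\delta y$. Lemma \ref{RH}, Proposition \ref{classical} and \eqref{betaimp} give there
\[
|\alpha|\lesssim\delta+\delta^3T\varphi_\delta(y)\lesssim\delta+A\varphi_\delta(y).
\]
On the part of the characteristic where $R(y')\ge T/4$, we have $r|b|\lesssim T\varphi_\delta(y)+C_Km$ and $\int|\zeta|\,dt\lesssim\delta^3$. On the rest, $r|b|\le C_Km$ by \eqref{late}. So $\int r|\zeta||b|\,dt\lesssim A\varphi_\delta(y)+C_Km^4$, and \eqref{albe} yields
\begin{equation}\label{alphaimp}
|\alpha|\lesssim A\varphi_\delta(y)+\delta+C_K\eta m .
\end{equation}

\emph{The bound for $U$.} Integrate $D_+(rq)=\alpha$ from the incoming shock, using $r\approx R(y')$ and $\int A\varphi_\delta(y)\,dt=o(1)A$. This gives
\begin{equation}\label{qimp}
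q=A/r+O(\delta+C_K\eta m).
\end{equation}
It follows that $\int|a|\,dt\lesssim m$ on the same characteristic. Since $D_+u=-c(a+2u/r)$, we get $|u|\lesssim m$.

Together with \eqref{ent}, these estimates improve \eqref{boot1}, if the $K_i$ are fixed large and then $\eta$ is small. On $\mathcal C$ we have $m\approx\eta$, while $A\varphi_\delta(y)$ and $T\delta\varphi(y')$ are $o(1)$. So $\alpha,\beta=O(\eta^2)$ there, by \eqref{betaimp} and \eqref{alphaimp}. With \eqref{qimp} this proves \eqref{onC}.\qed

\section{Estimates for the strong shock}\label{strong}

We prove Proposition \ref{strongprop}. Put $\iota=1/\theta$. In this section, implicit constants are absolute unless they multiply a power of $\eta$. We choose an absolute constant $K$, then $\iota$ small, then $\eta$ small, and finally $\ve$ small.

\subsection{The scale-invariant equations}
Define
\[
L=\theta q,\quad X=\frac{\theta rb}c,\quad Y=\frac{\theta ra}c,\quad M=\frac{\theta u}c,\quad E=r\pa_r\sigma,\qquad\pa_\pm=\frac rcD_\pm .
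\]
Since $\log c=L+\sigma$, equations \eqref{char} and \eqref{ab} give
\begin{gather}
\pa_+L=Y,\quad\pa_-L=X,\quad\pa_\pm\sigma=\pm E,\quad\pa_\pm\log r=\pm1+\iota M,\quad\pa_+M=-Y-(2+Y+E)M,\label{sc1}\\
\pa_-Y=\tfrac12Y^2-\tfrac32XY-X+\mathcal R_-,\qquad\pa_+X=\tfrac12X^2-\tfrac32XY+Y+\mathcal R_+,\label{sc2}
\end{gather}
where
\begin{align*}
\mathcal R_-&=\tfrac\iota2Y(X+Y)+\tfrac12E(3Y-X)+\iota M(4Y+X)+6\iota M^2,\\
\mathcal R_+&=\tfrac\iota2X(X+Y)+\tfrac12E(Y-3X)+\iota M(4X+Y)+6\iota M^2 .
\end{align*}
The barriers are built from
\[
k=k(L)=\tfrac23(1-e^{-3L/2}),\qquad k'=1-\tfrac32k .
\]
Let $\ell=\int c\,dt/r$ be the parameter of an outgoing characteristic, measured from the shock. We assume that in $\Omega_{\rm II}$, up to some time,
\begin{equation}\label{boot3}
-1.1k\le Y\le0,\qquad\tfrac1{10}k\le X\le2,\qquad X+|M|\le Kk,\qquad|E|\le K\iota k,\qquad\ell\le1 .
\end{equation}
At the point $(t_0,r_0)$ these hold strictly, by \eqref{onC} and Lemma \ref{RH}. They imply $|\mathcal R_\pm|\le C_K\iota k^2$.

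The gas ahead of the shock satisfies $|U_0|+r|\pa U_0|=o(1)$, by Proposition \ref{classical}. On the shock $k\gtrsim\eta$, since $L$ will be seen to increase. So the errors caused by $U_0$ can be included in $O(\iota k)$.

\subsection{The boundary condition}
Let $n=1-p_0/p\in(0,1)$, and let $\varsigma=(u-\dot R)/c$. The Rankine--Hugoniot conditions \cite{CF} are
\begin{equation}\label{strongRH}
\varsigma^2=1-\frac{\gamma+1}{2\gamma}\,n,\qquad
\frac{\theta(u-u_0)}c=-\frac n{(2+\iota)\varsigma},\qquad
\frac\rho{\rho_0}=1+\frac{2n}{2\gamma-(\gamma+1)n}.
\end{equation}
The scaled derivative along the shock is $\hat d=\frac12(1+\varsigma)\pa_-+\frac12(1-\varsigma)\pa_+$. By \eqref{char},
\[
\Lambda:=\hat dL=\tfrac12\big((1+\varsigma)X+(1-\varsigma)Y\big),\qquad
\frac\theta c\,\hat du=\tfrac12\big((1+\varsigma)X-(1-\varsigma)Y\big)+2\varsigma M .
\]

Up to errors from $U_0$, we have $\hat dn=(2+\iota)(1-n)\Lambda$ and $\hat d\sigma=O(\iota)\Lambda$. Differentiating the second relation in \eqref{strongRH}, we find
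\[
\frac\theta c\,\hat du=-\Gamma\Lambda+O(C_K\iota k),\qquad\Gamma=\varsigma+\frac{n(1-n)}{4\varsigma^3}.
\]
Also $2\varsigma M=-n+O(\iota k)$. Comparing the two expressions for $\hat du$ gives
\begin{equation}\label{BC}
(1+\varsigma)(1+\Gamma)X=2n+(1-\varsigma)(1-\Gamma)Y+O(C_K\iota k).
\end{equation}

When $\iota=0$ and $U_0=0$, we have $n=1-e^{-2L}=2(1-\varsigma^2)$ and $\Gamma=(3\varsigma^2-1)/(2\varsigma^3)$. In that case
\[
\tfrac32k\le n\le2k,\qquad2^{-1/2}\le\varsigma\le1,\qquad2^{-1/2}\le\Gamma\le1,\qquad(1-\varsigma)(1-\Gamma)\le0.086 .
\]
So for small $\iota$, \eqref{BC} and \eqref{boot3} give, on the shock,
\begin{equation}\label{shockbd}
0.72k\le X\le1.4k,\qquad X\le0.7,\qquad0.4k\le\Lambda\le1.4k,\qquad|M|\lesssim k,\qquad|E|\lesssim\iota k .
\end{equation}
For the second bound we used $2n/((1+\varsigma)(1+\Gamma))=4(1-\varsigma)/(1+\Gamma)\le0.687$, valid at $\iota=0$. For the last we used $\hat d\sigma=-\varsigma E$.

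In particular $j$ increases. So does $|\dot R|$, up to a factor $1+o(1)$, and hence $t\le t_0+1.1r_0$. Since $\hat d\log R=-\varsigma+\iota M$,
\begin{equation}\label{growth}
\frac{dL}{d\log(1/R)}=\frac\Lambda{\varsigma-\iota M}\approx k .
\end{equation}

\subsection{The outgoing characteristics}
A subscript $s$ marks the point at which an outgoing characteristic leaves the shock. The time remaining after that point is at most $(1+o(1))r_s/|\dot R_s|$, and $|\dot R_s|\ge(2^{-1/2}-C_K\iota)c_s$. Along the characteristic $c\le(1+C_K\iota)c_s$, because $Y\le0$. Therefore $r/r_s\le1+\sqrt2+C_K\iota$, and
\[
\ell\le0.9 .
\]
Let $g=ke^{3L/2}$. Then $\pa_+g=e^{3L/2}Y\ge-1.1g$, so $g\ge e^{-0.99}g_s\ge0.37g_s$. Similarly $0.37k_s\le k\le k_s$ and $c\approx c_s$.

\emph{The lower bound for $X$.} By \eqref{sc2},
\[
\pa_+\big((X-k)e^{3L/2}\big)=e^{3L/2}\big(\tfrac12X^2+\mathcal R_+\big)\ge-C_K\iota g_s .
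\]
With \eqref{shockbd}, this gives $Xe^{3L/2}\ge g-(0.28+C_K\iota)g_s\ge g/5$. Thus $X\ge k/5$.

\emph{The upper bound for $X$.} We have $-11/15\le Y\le0$. So wherever $X\ge0.7$,
\[
\pa_+X\le\tfrac12X^2+1.1(X-\tfrac23)+C_K\iota\le\tfrac12(X-\tfrac12)(X+3).
\]
Since $X_s\le0.7$, integration gives
\[
\frac{X-1/2}{X+3}\le\frac{0.2}{3.7}\,e^{7\ell/4}<0.27,
\]
and so $X<1.8$. Next, $\pa_+X\le2.1X+C_K\iota k$ gives $X\lesssim k$. The last equation of \eqref{sc1} gives $|M|\lesssim k$.

\subsection{The particle paths}
Write $\bar c(r)$ and $\bar k(r)$ for the values behind the shock when it is at radius $r\le4r_0$. By \eqref{growth} and Proposition \ref{weak}, they change by bounded factors when $r$ does. The previous step shows that $c\approx\bar c(r)$ and $k\approx\bar k(r)$ throughout $\Omega_{\rm II}$.

A particle which crosses the shock at radius $r_p$ has speed at most $C_K\iota\bar c$, and it has time $\lesssim r_p/\bar c(r_p)$ remaining. So $r\approx r_p$ along its path. Then $L$ changes by $O(1)$, and $\rho=e^{\iota L-2\sigma}$ changes by a bounded factor.

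The quantity $E/(\rho r^3)$ is constant on particle paths. If $r_p\le r_0$, then \eqref{shockbd} gives $|E|\lesssim\iota k$. If $r_p>r_0$ and the particle enters $\Omega_{\rm II}$, then $r_p\approx r_0$, and Lemma \ref{RH} gives $E=O(\eta^3)$. This is at most $\iota k$ for small $\eta$.

\subsection{The incoming characteristics}
Each incoming characteristic enters $\Omega_{\rm II}$ through $\mathcal C$. There $Y=-k(1+O(\eta))$, by \eqref{onC}. At a point where $Y=0$,
\[
\pa_-Y=-X+\mathcal R_-\le-\tfrac1{10}k+C_K\iota k^2<0 .
\]
At a point where $Y=-1.1k$, the relation $\pa_-k=(1-\frac32k)X$ gives
\[
\pa_-(Y+1.1k)=\tfrac12Y^2+\tfrac1{10}X+\mathcal R_->0 .
\]
So neither barrier is reached. We have now improved all of \eqref{boot3}, provided $K$ is large and $\iota$ is small. This fixes $\gamma_0$.

\subsection{The collapse}
By \eqref{growth}, $L$ grows at most like $C\log(1/R)$. With \eqref{boot3}, this bounds $U$ and its first derivatives by a power of $1/r$.

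By the same relation, $L\to\infty$ as $R\to0$. For large $L$, both $\varsigma$ and $\Gamma$ are close to $2^{-1/2}$, and $n$ is close to $1$. Then \eqref{BC} gives $X\ge0.66$, while $Y\ge-0.74$. So the right side of \eqref{growth} is at least $0.6$, and $\gamma p=e^{(2+\iota)L}\ge c_\ve R^{-1}$.

Finally, \eqref{strongRH} shows that $\rho$ is bounded on the shock, and that $|u|$ is at least a constant multiple of $\sqrt p$, with constant depending on $\gamma$ and $\eta$. This completes the proof.\qed

\appendix
\section{Derivation of the equations for the derivatives}\label{appA}

Write \eqref{char} as $D_0q=-u_r-2u/r$ and $D_0u=-c^2q_r$. Applying $D_0$ to the first equation gives
\[
D_0^2q=(c^2q_r)_r+\frac{2c^2}rq_r+u_r^2+\frac{2u^2}{r^2}.
\]
Let $\mathsf n=c\pa_r$. Then
\[
(c^2q_r)_r=\mathsf n^2q+(\theta\mathsf nq+\zeta)\mathsf nq,\qquad[D_0,\mathsf n]=\big((1+\theta)D_0q+2u/r\big)\mathsf n .
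\]
Now use $D_\mp D_\pm=D_0^2-\mathsf n^2\pm[D_0,\mathsf n]$, together with $D_0q=\frac12(a+b)$ and $\mathsf nq=\frac12(a-b)$. This gives \eqref{ab}. From it we obtain
\[
D_-\alpha=ra\big(\kappa a+\kappa'b+\tfrac12\zeta\big)-\tfrac12r\zeta b+u(4a+2b)+\frac{6u^2}r+qD_-(u+c),
\]
which proves the first part of \eqref{albe}. The second follows from the formal symmetry $(r,u)\mapsto(-r,-u)$, which exchanges $D_+$ and $D_-$.

\section{The Rankine--Hugoniot conditions}\label{appB}

\begin{proof}[Proof of Lemma \ref{RH}]
For both systems, the classical expansions \cite{CF} at an incoming shock are
\[
[w]=O(j^3),\quad[\sigma]=O(j^3),\quad[u]=-c_0j+O(j^2),\quad[z]=2c_0j+O(j^2),
\]
and $\dot R$ is the mean of $u-c$ on the two sides, up to $O(j^2)$. Each remainder is the indicated power of $j$ times a smooth function of $(j,U_0)$.

On each side, write the derivative along the shock as $d=D_-+s\,c\pa_r$. Then $s=\kappa j+O(j^2)$ behind, and $s=-\kappa j+O(j^2)$ ahead. By \eqref{char},
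\[
dz=c\Big(sa-2(1-s)\frac ur\Big)+H\,d\sigma,\qquad
dw=c\Big((2-s)b+2(1-s)\frac ur\Big)+H\,d\sigma,\qquad d\sigma=(s-1)\zeta .
\]
Also $|d\sigma|\lesssim j^2|dj|+j^3\A_0$.

Taking the jump of the first identity gives $dj=c_0j/r+O(j)(\A+\A_0)$. Since $\dot R=-c_0+O(|U|+|U_0|)$, this proves the bounds for $\log(Rj)$ and for $d\sigma$.

Taking the jump of the second gives
\[
[b]=\frac{c_0j}r+O(j)\Big(|b_0|+\frac{|U|+|U_0|}r\Big)+O(j^3)(|a|+|a_0|).
\]
In $[\beta]=r[b]+[(u-c)q]$ the two terms $\pm c_0j$ cancel, which proves the bound for $\beta$. The outgoing case follows by symmetry.

At a contact, $q$ and $u$ are continuous. So are their tangential derivatives $\frac12(a+b)$ and $-\frac12c(a-b)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{RP}]
We compare the velocity jump across an outgoing shock with that across a simple wave between the same pressures.

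In case (E), with pressure ratio $1+\vartheta$, these jumps are
\[
\frac{c_R\vartheta}\gamma\Big(1+\frac{\gamma+1}{2\gamma}\vartheta\Big)^{-1/2}\qquad\text{and}\qquad
\frac{c_R}\theta\big((1+\vartheta)^{\theta/\gamma}-1\big).
\]
In case (P) they are
\[
\Big(\frac{2[\rho][\rho^{\gamma-1}]}{(\gamma-1)(\rho+\rho_R)}\Big)^{1/2}\qquad\text{and}\qquad\frac{[\rho^\theta]}\theta .
\]
In each case, Taylor expansion shows that the first minus the second is $-c_R\Upsilon j^3+O(j^4)$, where $j=q-q_R$ and
\[
\Upsilon=\frac{(\gamma+1)(3\gamma-5)}{96}\ \text{ in case (E)},\qquad\Upsilon=\frac{(\gamma+1)(3-\gamma)}{96}\ \text{ in case (P)}.
\]
Our assumptions say exactly that $\Upsilon>0$.

Since $z_L=z_R$, the state $U_L$ lies on the simple wave curve through $U_R$. So at $q=q_L$, the velocity on the outgoing shock curve is below $u_L$ by $c_R\Upsilon d^3+O(d^4)$. As a function of $q$, the velocity has slope close to $1$ on that curve, and close to $-1$ on the incoming wave curve through $U_L$. The two curves therefore meet at
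\[
q-q_L=\tfrac12\Upsilon d^3\big(1+O(|U_R|+d)\big)>0 .
\]
Hence both waves are shocks, with the stated strengths.
\end{proof}

\end{document}
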